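# Approximation algorithms for odd cycle packing and edge-disjoint paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** Odd cycle packing and maximum edge-disjoint paths are two basic packing problems in undirected graphs. Each is fixed-parameter tractable and has an $O(\sqrt n)$-approximation, and for each the natural linear program has integrality gap $\Omega(\sqrt n)$. Whether the ratio $\sqrt n$ can be beaten has remained open. We give a randomized polynomial-time algorithm that finds $\Omega(\mathsf{OPT}^\delta)$ vertex-disjoint odd cycles in any graph, for a constant $\delta>0$. Together with a greedy algorithm, it yields an $O(n^{1/2-\alpha})$-approximation, for a constant $\alpha>0$.

The same framework, combined with a sparsification procedure, gives an $O(n^{1/2-\alpha})$-approximation for edge-disjoint paths, however dense the graph is. Our starting point is the method of Chekuri and Sidiropoulos for approximating the Euler genus, which replaces irrelevant vertices by patches to which approximate solutions can be extended.

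## 1 Introduction

In the *odd cycle packing* problem we are given an undirected graph, and we look for as many vertex-disjoint odd cycles as possible. In the *edge-disjoint paths* problem (EDP) we are given a simple undirected graph and a list of *demand pairs* of distinct vertices, and we want to connect as many pairs as possible by edge-disjoint paths. We write $n$ for the number of vertices and $\mathsf{OPT}$ for the optimum. Both problems are NP-hard, and both can be solved in polynomial time when $\mathsf{OPT}$ is bounded [KR10, RS95]. We study their approximability when it is not.

For odd cycle packing, Kawarabayashi and Reed [KR10] gave an $O(\sqrt n)$-approximation and showed that the natural relaxation has gap $\Theta(\sqrt n)$. The gap is topological. In a grid on the projective plane whose odd cycles are exactly the one-sided cycles, any two odd cycles meet, although a large half-integral packing exists [Ree99]. Constant ratios are known for planar graphs and graphs of bounded genus; see [STV22].

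For EDP, Chekuri, Khanna and Shepherd [CKS06] gave an $O(\sqrt n)$-approximation, again matching the integrality gap [GVY97]. Polylogarithmic ratios are known when the edge-connectivity is polylogarithmic [RZ10], or when every edge may be used twice [CL16]. A ratio of $2^{\log^{1-\varepsilon}n}$ is ruled out under standard assumptions [CKN18]. Chuzhoy, Kim and Li [CKL16] passed the $\sqrt n$ barrier for vertex-disjoint paths in planar graphs, where they route $\mathsf{OPT}^{1/19}/\log^{O(1)}n$ pairs. They left EDP open even in the plane. To our knowledge, no ratio below $\sqrt n$ has been published for either of our two problems in general graphs.

**Our results.** We show that $\sqrt n$ is not the right answer for either problem.

**Theorem 1.1 (Main result).** *There are constants $\delta,\alpha>0$ and a randomized polynomial-time algorithm for odd cycle packing that, with high probability, finds $\Omega(\mathsf{OPT}^\delta)$ cycles and achieves ratio $O(n^{1/2-\alpha})$.*

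**Remark 1.1.** The largest subdeterminant of the incidence matrix of a graph is $2^{\mathsf{OPT}}$ [GKS95]. So its logarithm can be estimated within a polynomial in polynomial time.

*Edge-disjoint paths.* Here a guarantee that is polynomial in $\mathsf{OPT}$, combined with the greedy algorithm, beats only the square root of the number of edges. Dense graphs need a second algorithm.

**Theorem 1.2 (Routing many pairs).** *EDP has a randomized polynomial-time algorithm with ratio $(1+n/\mathsf{OPT})\log^{O(1)}n$.*

**Theorem 1.3 (Approximating edge-disjoint paths).** *EDP has a randomized polynomial-time $O(n^{1/2-\alpha})$-approximation, for a constant $\alpha>0$.*

**Remark 1.2.** Our constants are very small, since they depend on the polynomial in the graph minor structure theorem [GSW25]. We do not determine the best possible exponents.

### 1.1 Overview of the algorithm for odd cycle packing

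We solve a promise problem: given that $k^{O(1)}$ disjoint odd cycles exist, find $k$.

**An idea from genus approximation.** Chekuri and Sidiropoulos [CS13] observe that a vertex which is irrelevant to an optimal solution may be relevant to an approximate one. They therefore remove *patches*, whose structure guarantees that an approximate solution of the remaining *skeleton* extends to the whole graph. The resulting bound is polynomial in $\mathsf{OPT}$, and a simple algorithm for large $\mathsf{OPT}$ then brings the ratio below $\sqrt n$. For the orientable genus they cut along short curves until the surface is orientable or a Möbius grid appears. We carry this plan over to packing problems.

**Computing the skeleton.** We must preserve a packing that is much larger than any structure we are able to find. Flat regions may carry this packing, so we do not aim for small treewidth. Our patches are instead the parts that contain large clique minors. Each either yields $k$ cycles, or yields one cycle at small cost, or can be replaced by a small clique so that every packing extends. When none is left, the polynomial-time structure theorem of Gorsky, Seweryn and Wiederrecht [GSW25] reduces the problem to a surface with vortices.

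**Packing on the surface.** Either a greedy sweep succeeds, or many optimal cycles are well connected to one grid, which we call the *hub*. Few of these cycles are one-sided. It follows that the hub has many odd two-sided ears, or else many odd ears together with an even Möbius band. In both cases we can close the ears into disjoint odd cycles.

### 1.2 Edge-disjoint paths

For small $\mathsf{OPT}$ we route vertex-disjoint paths in the line graph, using the same skeleton and hub. A Möbius band lets us reorder the paths that arrive at the hub, and so do terminals that are far from each other. Otherwise the surface puts the terminals in a linear order, and a dynamic program selects pairs that arrive without crossing.

For large $\mathsf{OPT}$ we use a second skeleton. It is a cut sparsifier in which all but $O(n\log^2n)$ edges have a private detour. A routing with congestion two in it extends to an edge-disjoint routing with little loss.

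*Discussion.* The role of one-sided cycles in graphs with few disjoint odd cycles is known from the structure theorems of [FJWY21] and, with polynomial bounds, [CGKMW25]. The use of two edge labellings, and the rerouting argument of Lemma 2.6, follow Huynh, Joos and Wollan [HJW19]. Lemma 4.1 for cycles is a variant of a theorem of [GGRSV09], and replacing a clique minor by a clique goes back to [RS95]. The distinction between scattered and clustered terminals, with nested cycles around the former, is taken from [CKL16]. We also use the greedy argument of [RS86], Baker's layering [Bak94], and short cycle decompositions [CGP+18].

### 1.3 Organization

Section 2 collects tools. Section 3 gives the algorithm, assuming two lemmas. The first is proved in Section 4. The second is prepared in Section 5, and is proved for cycles in Section 6 and for paths in Section 7. Section 8 treats EDP. Theorem 1.1 does not depend on Sections 7 and 8.

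## 2 Preliminaries

"Disjoint" means vertex-disjoint. We write $N(S)$ for the set of vertices outside $S$ with a neighbor in $S$, and $N[S]=S\cup N(S)$. The function $|N(\cdot)|$ is submodular. An *$X$-path* has distinct ends in $X$ and no inner vertex in $X$. The sets that can be linked to a fixed set by disjoint paths form a matroid. By Turán's bound, in a graph with $j$ vertices and $e$ edges we can find an independent set of size at least $j^2/(j+2e)$.

In a *signed graph*, loops and parallel edges are allowed and every edge is even or odd. A walk is odd if it uses an odd number of odd edges. *Switching* at a vertex flips its non-loop edges and preserves the parity of cycles. An embedded graph has a *signature*, which is a signing whose odd cycles are the one-sided cycles. It can be chosen even on any given disk.

A *$p$-near-embedding* of a graph deletes at most $p$ *apices* and writes the rest as the union of a graph $G_0$ and at most $p$ disjoint *vortices*. The graph $G_0$ is drawn in a surface of Euler genus at most $p$. Each vortex meets $G_0$ in vertices $x_1,\dots,x_r$, which lie in this order on the boundary of its own disk, whose interior avoids $G_0$. The vortex has a path decomposition with bags $B_1,\dots,B_r$ of size at most $p$, where $x_j\in B_j$.

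**Theorem 2.1 ([GSW25, Section 17]; see also [GSTW25, Section 4]).** *There are a polynomial $p$ and a randomized algorithm that, given $G$ and $t$, runs in time $(n+t)^{O(1)}$. With high probability it returns a $K_t$-minor model, or a tree decomposition of adhesion at most $p(t)$ with a $p(t)$-near-embedding of every torso.*

Given a $K_t$-model, call a vertex set *big* if it contains a branch set. Call $Z$ *linked* if $|N(S)|\ge|Z|$ for every big set $S$ disjoint from $Z$.

**Theorem 2.2 (Robertson and Seymour [RS95, Section 5]).** *If $Z$ is linked and $t\ge2|Z|$, then for every partition $Z_1,\dots,Z_j$ of $Z$ there are disjoint connected sets $T_i$ with $T_i\cap Z=Z_i$.*

The inductive proof uses only contractions, deletions and minimum cuts, so it finds these sets in polynomial time.

**Theorem 2.3 (Geelen et al. [GGRSV09]).** *In a signed graph we can find, in polynomial time, $\ell$ disjoint odd $X$-paths or a set of at most $2\ell-2$ vertices meeting all odd $X$-paths.*

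**Theorem 2.4 ([Epp00, DMW17]).** *Given a graph of radius $r\ge1$ drawn in a surface of Euler genus $g$, we can compute a tree decomposition of width at most $(2g+3)r$ in polynomial time.*

Two intervals with no common endpoint are *in series*, *nested*, or *crossing*. A family is *crossing* if every two of its members cross, and *non-crossing* if no two do. The first two relations are partial orders, so two applications of Mirsky's theorem give the following.

**Lemma 2.5 (Intervals).** *Among more than $abc$ intervals, no two with a common endpoint, we can find $a+1$ in series, $b+1$ nested, or $c+1$ crossing.*

We use the same words for loops that meet only at a common base point, according to the order of their ends around it.

**(T)** *In a surface of Euler genus $g$, a crossing family of two-sided loops has at most $g+1$ members. A non-crossing family of one-sided loops has at most $g$.*

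The first bound is Euler's formula, since such loops form an orientable ribbon graph with at most two faces. The second holds because the loops can be perturbed into disjoint one-sided curves.

**Lemma 2.6 (Rerouting).** *Let $\mathcal T$ be a family of disjoint trees, each meeting $X$. Let $\mathcal L$ be a family of disjoint odd $X$-paths, or a linkage from a set $Z$ to $X$. In polynomial time we can replace $\mathcal L$ by a family of the same kind and size, so that every tree it meets contains one of its ends in $X$.*

*Proof.* Suppose a tree $T$ violates this. Let $S$ be a shortest path in $T$ from $\mathcal L$ to $X$, starting at a vertex $x$ of $P\in\mathcal L$. Replace by $S$ the part of $P$ between $x$ and an end in $X$. For odd $X$-paths, exactly one of the two choices gives an odd path. The discarded part leaves $T$, so it has an edge in no tree. Thus the number of edges of $\mathcal L$ outside the trees drops, and we repeat. ∎

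**Lemma 2.7 (Blocks).** *Let $F$ be a cycle of length at least three with only even edges, in a signed graph with no odd $V(F)$-path. In polynomial time we can find $k$ disjoint odd cycles, or fewer than $k$ vertices whose deletion leaves no odd cycle in any component meeting $F$.*

*Proof.* Let $B$ be the block containing $F$, and suppose it has an odd cycle $C$ that is not a loop. If $C$ meets $F$ twice, one of its segments is an odd $V(F)$-path. Otherwise two disjoint paths from $C$ to $F$ and a suitable arc of $C$ form one. So there is no such $C$.

Deleting the non-loop edges of $B$ splits its component into disjoint pieces, one for each vertex of $B$. Every odd cycle of the component lies in a piece. If $k$ pieces contain odd cycles, we are done. Otherwise we delete the vertices of $B$ in those pieces. ∎

## 3 The algorithm

We treat cycles and paths together.

**Definition 3.1 (Instances and packings).** A *cycle instance* is a signed graph. A *path instance* is a graph with demand pairs, whose two ends may now coincide. A connected vertex set is *good* if it induces a graph with an odd cycle, or contains a demand pair, respectively. A *packing* is a family of disjoint good sets, and $\nu$ is the maximum size of a packing.

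**Theorem 3.2 (The promise problem).** *There are $\delta>0$ and a randomized polynomial-time algorithm that, given an instance and $k\ge2$ with $\nu\ge k^{1/\delta}$, finds a packing of size $k$ with high probability.*

The proof rests on two lemmas, whose proofs we postpone. Put $y=8k^2$ and $t=4y$.

**Lemma 3.3 (Computing a skeleton).** *Given an instance $I$, we can find in randomized polynomial time either a packing of size $k$, or an instance $I'$ of the same kind with a tree decomposition as in Theorem 2.1, such that:*

1. *$\nu(I')\ge(\nu(I)-ky^2)/(2y)$.*
2. *Every packing of $I'$ extends in polynomial time to a packing of $I$ that is at least as large.*

The next definition keeps what we need from a near-embedding.

**Definition 3.4 (Scaffold).** A *$q$-scaffold* for $G$ is a simple graph $\hat G$ drawn in a surface of Euler genus at most $q$, together with a nonempty connected set $\sigma(v)\subseteq V(\hat G)$ for every $v\in V(G)$, called its *shadow*. Some vertices of $\hat G$ are *dirty*, and the others are *clean*. We require:

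1. The dirty vertices are covered by at most $q$ faces.
2. Adjacent vertices have intersecting or adjacent shadows, and every vertex of $\hat G$ is in at most $q$ shadows.
3. A clean vertex $x$ is a vertex of $G$, has $\sigma(x)=\{x\}$, and is in no other shadow. Edges of $\hat G$ between clean vertices are edges of $G$.

The shadow of a set is the union of the shadows of its vertices, so connected sets have connected shadows.

Every subgraph $G$ of a $q$-near-embedded graph without apices has a $q$-scaffold. Take $G_0\cap G$, draw the path $x_1\dots x_r$ along each vortex disk, and make its vertices dirty. For a vortex vertex $v$, put $\sigma(v)=\{x_j:v\in B_j\}$. We always assume $q\ge20$.

**Lemma 3.5 (Packing with a scaffold).** *Given an instance with a $q$-scaffold and $\nu\ge q^{210}$, we can find a packing of size $q$ in polynomial time.*

We need two simple facts before combining these lemmas.

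**Lemma 3.6 (Overlapping shadows).** *Among the shadows of $j$ disjoint connected sets, at most $7q^2j$ pairs intersect. Hence we can select $j/(15q^2)$ of the sets with disjoint shadows.*

*Proof.* Shadows meet only in dirty vertices, so ignore those with none. Using at most $q$ handles, add a vertex adjacent to all dirty vertices. In each shadow, contract every component of its clean part into a dirty neighbor in that shadow. Delete the other clean vertices.

The result has radius one and Euler genus at most $3q$, so it has a tree decomposition with bags of size at most $6q+4$. The shadows are still connected, and each vertex is in at most $q$ of them. Their intersection graph therefore has treewidth less than $7q^2$, which bounds its number of edges. The last claim is Turán's bound. ∎

**Lemma 3.7 (Sweeping).** *Given an instance with a rooted tree decomposition, we can compute nodes $u_1,\dots,u_j$ and disjoint sets $V_1,\dots,V_j$ such that:*

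1. *$V_i$ contains a good set, but $V_i$ minus the bag of $u_i$ does not.*
2. *Every good set lies in some $V_i$, or meets the adhesion set between some $u_i$ and its parent.*

*In particular, every good set meets the bag of some $u_i$.*

*Proof.* Choose a lowest node $u_i$ such that the remaining vertices appearing only in its subtree contain a good set. Let $V_i$ consist of these vertices. Delete $V_i$ and the adhesion set above $u_i$, and repeat while a good set remains. The choice of $u_i$ gives (1). For (2), consider the first step that deletes a vertex of the good set, and use its connectivity. ∎

*Proof of Theorem 3.2.* Apply Lemma 3.3, put $q=\max\{p(t),k,20\}$, and sweep the decomposition of $I'$. If $j\ge k$ we are done. Otherwise, for some $i$, the instance $H$ induced by $V_i$ minus the apices at $u_i$ has
$$\nu(H)\ge\nu(I')/k-2q.$$
We try every $i$. Let $B$ be the part of $H$ in the bag of $u_i$, and call the components of $H-B$ *flaps*. No flap contains a good set, and the neighbors of a flap form a clique in the torso.

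Define an instance $H'$ by starting from $H[B]$.

- For a cycle instance, consider each flap $F$ and all $u,v\in N_H(F)$, allowing $u=v$. Add an edge $uv$ of each parity attained by a $u$–$v$ walk with interior in $F$.
- For a path instance, make each $N_H(F)$ a clique. Replace each end of a pair that lies in a flap $F$ by a vertex of $N_H(F)$, in all possible ways.

The trace on $B$ of a good set of $H$ is good in $H'$, so $\nu(H')\ge\nu(H)$. Also, $H'$ has a $q$-scaffold, which is a $q^5$-scaffold too. If $\delta$ is small enough, Lemma 3.5 finds a packing of size $q^5$ in $H'$.

By Lemma 3.6, $q^3/15$ of its members have disjoint shadows. Contracting these shadows gives a graph of Euler genus at most $q$ on at least $q$ vertices, whose average degree is at most 12. So we can select $q^3/195\ge k$ members that are pairwise non-adjacent in $H'$. No flap is adjacent to two of them. Adding to each member its adjacent flaps gives a packing in $H$, which extends to $I$. ∎

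*Proof of Theorem 1.1.* Make all edges odd and run Theorem 3.2 for every $k\le n$. This finds $\Omega(\mathsf{OPT}^\delta)$ cycles, since a single odd cycle is easy to find.

Also run the greedy algorithm that repeatedly removes a shortest odd cycle. At least half of the optimal cycles have length at most $2n/\mathsf{OPT}$. While one of these survives, a greedy step destroys at most $2n/\mathsf{OPT}$ optimal cycles. So the greedy algorithm finds at least $\mathsf{OPT}^2/(4n)$ cycles. The better solution has ratio
$$O\big(\min\{\mathsf{OPT}^{1-\delta},\,n/\mathsf{OPT}\}\big)=O\big(n^{(1-\delta)/(2-\delta)}\big)=O\big(n^{1/2-\delta/4}\big).\qquad∎$$

## 4 Computing a skeleton

We first show that a clique minor is either useful or can be cut off. Note that a big set $S$ contains every branch set that avoids $N(S)$.

**Lemma 4.1 (Isolating a clique minor).** *Given an instance and a $K_t$-model, we can find in polynomial time a packing of size $k$, or a connected big set $C$ with $|N(C)|\le y$ that contains no good set.*

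*Proof for cycle instances.* Fix a spanning tree in each branch set and one edge between every two trees. Switch so that the trees are even. If $k$ disjoint triples of trees span odd cycles, we are done. Otherwise ignore the trees in a maximal family of disjoint such triples, and switch so that the rest of the model is even. Choose a root in each remaining tree.

The double cover of $G$ has vertices $v^+,v^-$, with even edges preserving the sign and odd edges changing it. Let $A^+,A^-$ be the copies of the roots, and let $\ell=12k+1$.

Suppose fewer than $\ell$ vertices separate $A^+$ from $A^-$, and let $Y$ be their projection. Let $C$ be the component of $G-Y$ containing the branch sets that avoid $Y$. An odd cycle in $C$ would connect the two copies of a root, so $C$ is as required.

Otherwise there are $\ell$ disjoint $A^+$–$A^-$ paths. Apply Lemma 2.6 to the lifted trees with $X=A^+\cup A^-$, calling an edge odd if exactly one of its ends is in $A^-$. The paths now meet at most $2\ell$ lifted trees, and they project to odd walks between roots. Contract each tree that these walks do not meet. We obtain an even clique $A$ with more than $3k+2$ vertices.

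Any $k$ disjoint odd $A$-paths close into $k$ disjoint odd cycles. If Theorem 2.3 returns a set $Y$ instead, delete $Y$ and apply Lemma 2.7 with an even cycle through $A\setminus Y$. Its second outcome is impossible. Indeed, at most $3k$ vertices would be deleted in all. Each lies on at most two walks and in the end trees of at most two walks. So some walk and its end trees would survive, and with a surviving vertex of $A$ they contain an odd closed walk. Thus we get $k$ disjoint odd cycles, and they lift to a packing in $G$.

*Proof for path instances.* Greedily choose disjoint pairs whose union $Z$ is linked. If we reach $k$ pairs, Theorem 2.2 connects them. Otherwise $|Z|\le2k-2$. All minimal sets below can be found by minimum cuts.

Let $C_0$ be a minimal big set avoiding $Z$ with $|N(C_0)|=|Z|$. It is connected, and its proper big subsets have at least $|Z|+1$ neighbors.

Let $e$ be a pair inside $C_0$. Since $Z\cup e$ is not linked, some big set $S$ avoiding $Z\cup e$ has $|N(S)|\le|Z|+1$. The set $S\cap C_0$ is big, and by submodularity it satisfies the same bound. Let $C_e$ be a minimal big subset of $C_0\setminus e$ with $|Z|+1$ neighbors, and put $R_e=C_0\setminus C_e$.

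If $R_e$ meets $R_f$, then $|N(C_e\cup C_f)|\ge|Z|+1$. Submodularity and minimality then give $C_e=C_e\cap C_f=C_f$. So the sets $R_e$ are equal or disjoint.

If there are fewer than $3k$ distinct ones, then $C_0\cap\bigcap_eC_e$ has at most $2k+6k^2\le y$ neighbors, is big, and contains no pair. We take its big component.

Otherwise, consider a vertex of $N(C_0)\setminus N(C_e)$. All its neighbors in $C_0$ lie in $R_e$, so it determines $R_e$. Hence at least $k$ of the distinct sets satisfy $N(C_0)\subseteq N(C_e)$. For these, just one vertex of $R_e$ is adjacent to $C_e$. As $C_0$ is connected, so is $R_e$. These sets form a packing. ∎

*Proof of Lemma 3.3.* In a path instance we will *mark* some vertices. Marked vertices are pairwise non-adjacent, and each has a clique of size at most $y$ as its neighborhood. A *weak packing* is a family of good sets, each with an unmarked vertex, that overlap only in marked vertices. A marked vertex is in at most $y$ members, because each of them contains one of its neighbors. We follow a weak packing, initially an optimal packing.

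Run Theorem 2.1, and stop if it returns a decomposition. Otherwise apply Lemma 4.1, and assume that it returns $C$.

If $N[C]$ is good, record it and delete it. The members that we lose all meet $N(C)$, so there are at most $y^2$ of them. After $k$ such steps we stop.

If $N[C]$ is not good, let $C_1$ be $C$ together with its marked neighbors. Then $N[C_1]=N[C]$, and $N(C_1)$ is unmarked. Choose a big set $C'\subseteq C_1$ minimizing first $|N(C')|$ and then $|C'|$. This is our patch. It is connected, and its boundary $X=N(C')$ is unmarked, since adding a marked neighbor to $C'$ would shrink the boundary.

The patch contains at least $t-y\ge2(y+1)$ branch sets. By minimality, both $X$ and $X\cup\{r\}$ are linked in $G[N[C']]$, for every $r\in C'$. We replace the patch as follows.

- In a cycle instance, switch so that $N[C']$ has only even edges. Delete $C'$ and add an even clique on $X$.
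- In a path instance, make $X$ a clique and contract $C'$ to a marked vertex $x$, which inherits the ends of pairs in $C'$.

Every member of the weak packing that meets $C'$ also meets $X$. So the images of the members form a weak packing of the same size.

Conversely, take a packing of the new instance. We may assume that $x$ is used only as the end of a pair, where it stands for some $r\in C'$. Partition $X$, together with $r$ if it is needed, according to the members of the packing, with unused vertices as singletons. Theorem 2.2 connects the parts disjointly inside $N[C']$. This extends the packing. In a cycle instance parities are preserved, because $N[C']$ is even.

Each step reduces the number of vertices, so the process ends. Undoing the steps, and adding the recorded sets, proves (2). It also gives a packing of size $k$ if we stopped early.

The final weak packing has at least $\nu(I)-ky^2$ members. Remove from each member its marked vertices other than the ends of its pair. It stays connected and now meets fewer than $2y$ other members. This proves (1). ∎

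## 5 Computing a hub

We now begin the proof of Lemma 3.5. For a component $K$ of $\hat G-Y$, the *restriction* to $K$ is the instance induced by the vertices whose shadows lie in $K$, with scaffold $K$. We draw $K$ cellularly, using the inherited rotation system and signature. The Euler genus does not increase. A face of $K$ in the original surface has at most $q+1$ boundary walks, so the dirty vertices lie on at most $2q^2$ faces. Lemma 3.6 remains valid in every restriction.

Assume that $\hat G$ is connected and cellularly drawn in a surface $\Sigma$. Its *radial graph* $\Gamma$ has a node for every vertex and face, and an edge for every corner. It is drawn in $\Sigma$, meeting $\hat G$ only in vertices. Given a vertex $c$, the *level* of a vertex $v$ is $\frac12\operatorname{dist}_\Gamma(c,v)$. Levels on a common face differ by at most one. A cycle in an annulus is *essential* if it is not contractible there.

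**Lemma 5.1 (Clean annuli).** *Let $d\ge10$, $a\ge1$ and $\Lambda=6q^2d$. Let $Q$ be a component of the subgraph induced by the levels $\ge a+\Lambda$. We can compute at most $q+1$ closed annuli such that:*

1. *Each annulus is clean and contains $d$ disjoint essential cycles with levels in $[a,a+\Lambda)$, two of which form its boundary.*
2. *Every path from a level below $a$ to $Q$ crosses one of the annuli.*
3. *If there is more than one annulus, these cycles do not separate $\Sigma$. If there is just one, it separates $c$ from $Q$.*

*Proof.* For $a\le j\le a+\Lambda$, let $Q_j\supseteq Q$ be the component of the levels $\ge j$. The levels below $j$ are connected through faces, and every other component of the levels $\ge j$ has an edge to them. So all vertices outside $Q_j$ lie in one face $\varphi_j$ of $Q_j$. The boundary vertices of $\varphi_j$ have level $j$, because each lies on a face of $\hat G$ with an edge leaving $Q_j$. Hence $\overline{\varphi_j}\subset\varphi_{j+1}$.

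Let $S_j$ be $\varphi_j$ minus a thin open collar. Both $S_j$ and its complement are connected, so $S_j$ has at most $q+1$ boundary circles. For the same reason, every component of the *slab* $S_{j+1}\setminus\operatorname{int}S_j$ has boundary on both $S_j$ and $S_{j+1}$. Its Euler characteristic is therefore at most zero, with equality only for an annulus. These characteristics sum to at least $\chi(\Sigma)-2\ge-q$. So all but $q$ slabs consist of annuli. Each such annulus contains a boundary walk of $\varphi_j$ homotopic to its core, and hence an essential cycle of level $j$.

The vertices in slab $j$ are those of $Q_j\setminus Q_{j+1}$, so the vertices of a face meet at most two slabs. Thus at most $5q^2$ slabs are dirty or not annular, and some $d$ consecutive slabs are neither. They stack into annuli, which we trim at their first and last cycles. Claims (2) and (3) follow because these annuli lie between two connected subsurfaces. ∎

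A *web* consists of disjoint essential cycles $C_1,\dots,C_d$ of an annulus, in this order, and disjoint paths from $C_1$ to $C_d$. These are its *rings* and *spokes*. We require each spoke to meet each ring in a single path.

**Lemma 5.2 (Webs).** *If an annulus bounded by two cycles contains $d$ disjoint essential cycles and is crossed by $j$ disjoint paths, then we can compute a web in it with $d$ rings and $j$ spokes.*

*Proof.* The argument is standard. Let $C_1$ be the inner boundary, and let $C_{i+1}$ be the innermost essential cycle strictly outside $C_i$. Trim the paths so that they meet $C_1$ and $C_d$ only at their ends. A *hill* over $C_i$ is a subpath that leaves $C_i$ outwards and returns to it. A path that leaves $C_i$ inwards must meet $C_{i-1}$ before returning, by the choice of $C_i$. It then has a hill over $C_{i-1}$.

Take a hill over $C_i$ with $i$ minimal, and the arc $S$ of $C_i$ that bounds a disk with it. Another path meeting $S$ could escape this disk only by leaving $C_i$ inwards, contradicting the minimality of $i$. So we may replace the hill by $S$ and shortcut. This reduces the number of edges outside the rings. When no hill remains, the paths are spokes. ∎

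**Definition 5.3 (Stations and hubs).** A *station* of order $m$ is a web in a clean annulus, with $m$ spokes and with rings $C_1,\dots,C_{2m}$ that separate $\Sigma$. Its *region* and *core* are the closed sides of $C_{2m}$ and $C_m$ that contain $C_1$. The rings $C_{m+1},\dots,C_{2m}$ are its *frames*. The last vertices of the spokes on $C_m$ are its *ports*. A *hub* is a station whose region is a clean disk.

Rings are clean. So a connected set of $G$ that avoids a ring has its shadow on one side of it, and we say that it lies on that side.

Given a hub, let $X$ be its set of ports, ordered along $C_m$. A *chord* is a pair of ports, viewed as an interval. Let $G^\circ$ and $\hat G^\circ$ be obtained by deleting the vertices of the core other than the ports.

If $|Y|<m$, all rings and spokes that avoid $Y$ lie in one component of $G-Y$, or of $\hat G-Y$. We call it the *principal* component. A connected set $P$ of $G$ is *tied* to the hub if, whenever $|Y|<m$, some clean path avoiding $Y$ joins $P$ to a ring avoiding $Y$. A set that meets $m$ rings is tied.

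**Lemma 5.4 (Computing a hub).** *Let $\nu\ge q^{210}$ and $m=q^{34}$. In polynomial time we can find a packing of size $q$, or a list of candidates. Each candidate is a restriction with $q$ hubs of order $m$ whose regions are disjoint. For some candidate there is a family $\mathcal P$ of $q^{160}$ odd cycles, or paths joining demand pairs, that have disjoint shadows and are tied to all $q$ hubs. Each such path splits into two disjoint tied subpaths.*

*Proof.* Shrink the members of an optimal packing to cycles or paths. If $q$ components of $\hat G$ carry good sets, we are done. Otherwise, by Lemma 3.6, one component carries $q^{204}$ members with disjoint shadows. We try every component, so assume that this one is $\hat G$.

Fix $c$, and put $d=4m$, $\Lambda=6q^2d$ and $L=2(\Lambda+1)$. Choose a residue modulo $L$, and call the positive levels with this residue *cut levels*. Keep a member if $[\tau,\tau+\Lambda]$ contains no cut level, where $\tau$ is the least level in its shadow. For some residue we keep at least half of the members, and we try all residues.

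A *cell* is a component of the levels $\ge j$, for a cut level $j$. Its *rim* is its set of vertices of level $j$. We also regard $\hat G$ as a cell with empty rim. The cells form a tree under inclusion.

Let $H_Q$ be the cell $Q$ with each child contracted. In $\hat G\cup\Gamma$, contract the children and the nodes at distance less than $2j$ from $c$. This shows that $H_Q$ is a subgraph of a graph of radius at most $2L+1$ drawn in $\Sigma$. Take a tree decomposition of $H_Q$ from Theorem 2.4. Replace each contracted child by its rim, and add the rim of $Q$ to every bag. Attach the decomposition of each child to a bag containing its rim.

We obtain a tree decomposition of $\hat G$ in which every bag is a union of at most $q^{40}$ rims and single vertices. Putting $v$ into every bag that meets $\sigma(v)$ turns it into a tree decomposition of $G$. If every rim meets fewer than $q^{162}$ kept shadows, then every bag meets at most $q^{202}$ kept members. In that case Lemma 3.7 gives a packing of size $q$.

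Otherwise $q^{162}$ kept shadows meet the rim of a cell $Q$ at some level $j$. Each of them also has a vertex of level below $j-\Lambda$. So $q^{160}$ of them cross the same annulus of Lemma 5.1, and the corresponding members form $\mathcal P$. We try all cells and annuli. Lemma 5.2 gives a web $W$ with $4m$ rings and $5mq$ spokes, and every member of $\mathcal P$ meets all its rings.

Split the spokes into $q$ groups of $5m$ consecutive ones. Each group spans a rectangle. In it, the rings of $W$ and the outer $2m$ spokes on each side form $2m$ concentric cycles. With the outer halves of the middle $m$ spokes, these cycles form a hub.

A set that meets $m$ rings of $W$ is tied to this hub, because $Y$ avoids one of those rings, one middle spoke, and one ring of the hub. Finally, split each path just after it has met $m$ rings of $W$. ∎

We run the remaining steps on every candidate, and analyze them on the right one. The next two lemmas describe what a hub can do.

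**Lemma 5.5 (Joining chords).**

1. *Any non-crossing family of chords can be joined by disjoint paths in the core.*
2. *Suppose we have $9q^3$ chords and a crossing family of $19q^2$ disjoint $X$-paths in $G^\circ$, all ends being distinct. Then $q$ of the chords can be joined by disjoint paths that use only the core and these $X$-paths.*

*Proof.* For (1), let the height of a chord be one more than the largest height nested inside it. Join a chord of height $h$ along its two spokes and the ring $C_{m-h}$.

For (2), by (1) and Lemma 2.5 we may assume that $9q$ chords $u_iv_i$ cross, with $u_1<\dots<u_{9q}<v_1<\dots<v_{9q}$. Take $18q+1$ blocks of $q$ consecutive $X$-paths. Each block spans two intervals of ports, and all these intervals are disjoint. So for some block neither interval contains any $u_i$ or $v_i$.

These two intervals cut the line into three parts. Some $q$ chords have their $u_i$ in one part and their $v_i$ in one part. We now have four disjoint intervals, two for the chords and two for the block. Match the former to the latter without crossing, and join matched intervals by nested chords using (1). The order is reversed twice, so $u_i$ is joined to $v_i$. ∎

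**Lemma 5.6 (Odd ears).** *Let $H$ be $G$ or $\hat G$, with a signing that is even on the region of the hub. Let $2\ell+k<m$. We can find $\ell$ disjoint odd $X$-paths in $H^\circ$, or $k$ disjoint odd cycles, or fewer than $2\ell+k$ vertices whose deletion leaves no odd cycle in the principal component.*

*Proof.* Suppose Theorem 2.3 returns a set $Y$, and let $F$ be a frame avoiding $Y$. An odd $V(F)$-path in $H-Y$ would lie outside $F$. It would extend, along $F$ and two spokes avoiding $Y$, to an odd $X$-path of $H^\circ-Y$. So there is none, and we apply Lemma 2.7 to $H-Y$. The final principal component contains a spoke, and therefore meets $F$. ∎

## 6 Packing odd cycles near a hub

*Proof of Lemma 3.5 for cycle instances.* If the regions of all $q$ hubs contain odd cycles, we are done. Otherwise fix a hub whose region does not, and switch so that its edges are even. Choose the signature of $\hat G$ to be even there too.

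Fix a *base point* $\pi(v)\in\sigma(v)$ for each $v\in V(G)$. For each edge $uv$, choose a path from $\pi(u)$ to $\pi(v)$ within $\sigma(u)\cup\sigma(v)$. Let $\omega(uv)\in\mathbb Z_2$ be its parity in the signature. Write $\varepsilon(uv)\in\mathbb Z_2$ for the given parity of the edge. Both labellings vanish on the region of the hub.

The shadow of a cycle with $\omega=1$ contains a one-sided cycle. So at most $q$ members of $\mathcal P$ have $\omega=1$. By Lemma 3.6, any family of disjoint cycles has at most $15q^3$ members with $\omega=1$.

Let $\ell=q^9$. Apply Lemma 5.6 to $G$ with parameters $3\ell$ and $q^4$, once with the signing $\varepsilon$ and once with $\varepsilon+\omega$. The third outcome is impossible: some member of $\mathcal P$ with $\omega=0$ avoids the deleted set, is odd in both signings, and lies in the principal component because it is tied. In the second outcome, at least $q^4-15q^3\ge q$ of the cycles have $\varepsilon=1$, and we are done.

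So we have $3\ell$ disjoint $X$-paths with $\varepsilon=1$, and a family $\mathcal R$ of $\ell$ disjoint $X$-paths with $\varepsilon+\omega=1$. Apply Lemma 2.6 to $\mathcal R$, with the former paths as trees. Then $\mathcal R$ meets at most $2\ell$ of them. Let $\mathcal Q$ consist of $\ell$ that it does not meet.

At least half of $\mathcal R$ has the same type $(\varepsilon,\omega)$, which is $(1,0)$ or $(0,1)$. Pass to a subfamily of these with disjoint shadows, and discard the at most $q$ whose shadows contain a one-sided cycle. More than $19q^4$ paths remain. The shadow of each contains a path between its ports whose parity in the signature is $\omega$. Contracting the core turns these paths into loops, to which (T) applies.

If the type is $(1,0)$, the loops are two-sided, so no $q+2$ of them form a crossing family. Lemma 2.5 gives $q$ non-crossing ones. Closing the corresponding paths through the core, by Lemma 5.5(1), gives $q$ disjoint odd cycles.

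If the type is $(0,1)$, the loops are one-sided, so no $q+1$ of them are non-crossing. Lemma 2.5 gives a crossing family of $19q^2$ even $X$-paths. Apply Lemma 5.5(2) to this family and the chords of $\mathcal Q$. It closes $q$ paths of $\mathcal Q$ by disjoint even paths, which again gives $q$ disjoint odd cycles. ∎

## 7 Routing near a hub

We now prove Lemma 3.5 for path instances. For one of the $q$ hubs, at least half of the paths in $\mathcal P$ have both ends outside its region. We try every hub, and keep only these paths. Fix base points $\pi(v)\in\sigma(v)$, and put
$$\kappa=q^4,\qquad\rho=q^{12},\qquad R=q^{18}.$$

A pair is *admissible* if its ends lie outside the region and in the component of $G$ containing the hub. A vertex set is *free* if it can be linked to the ports by disjoint paths in $G^\circ$. A set of $j$ pairs is free if its ends form a free set of size $2j$.

We use the following observation.

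**(B)** *Let $|Y|<m$, and let $z$ be in the principal component of $G-Y$, on or outside a frame that avoids $Y$. Then $z$ is joined to a port in $G^\circ-Y$.*

Indeed, we walk to that frame, follow it to a spoke avoiding $Y$, and follow the spoke.

**Lemma 7.1 (Free pairs).** *Any set of at most $m/2$ pairs joined by $\mathcal P$ is free. If $J$ is a free set of $j$ pairs and $4j+2\le m$, then among any $2j+1$ pairs joined by $\mathcal P$, one can be added to $J$.*

*Proof.* A set $Y$ smaller than the number of ends avoids one of the disjoint tied halves. By (B), it does not separate the corresponding end from the ports. Menger's theorem gives the first claim.

If none of the $2j+1$ pairs could be added, their ends together with those of $J$ would have matroid rank at most $2j+(2j+1)$. This contradicts the first claim. ∎

**Lemma 7.2 (Dirty paths).** *Among disjoint paths of $\hat G$ that join two disjoint clean connected subgraphs and are internally disjoint from them, at most $5q^3$ have a dirty vertex.*

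*Proof.* If $j$ of the paths have dirty vertices on one face, then adding a vertex in that face creates a $K_{3,j}$ minor. Euler's formula gives $j\le2q+2$. There are at most $2q^2$ faces to consider. ∎

### 7.1 Cutting the surface

To *cut* a set $Y\subseteq V(\hat G)$ is to restrict to the principal component of $\hat G-Y$. The rings and spokes avoiding $Y$ contain a hub of order $m-|Y|$, and we rename this order $m$. We discard the at most $|Y|$ paths of $\mathcal P$ whose shadows meet $Y$. The other paths survive. Their halves are tied to the new hub, as we see by adding $Y$ to the set in the definition. We will cut at most $q^{20}$ vertices in all, so $m\ge q^{33}$ throughout.

The *rank* of $S\subseteq V(\hat G)$ is the least $|Y|$ such that the principal component of $\hat G-Y$ avoids $S$, capped at $m$. It is computed by one minimum cut for each ring. It is subadditive and at most $|S|$, and a set meeting $j\le m$ rings has rank at least $j$. The rank of a subgraph of $\Gamma$ is that of its vertices in $\hat G$.

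First, apply Lemma 5.6 to $\hat G$ and its signature, with parameters $q^7$ and $q+1$. The second outcome is impossible, since there are at most $q$ disjoint one-sided cycles.

In the first outcome, (T) and Lemma 2.5 give a crossing family of $q^5$ paths. They join two disjoint arcs of $C_m$, so all but $5q^3$ are clean. By Lemma 7.1 we can greedily choose $9q^3$ free admissible pairs. By Lemma 2.6 we can link their ends to the ports while meeting at most $18q^3$ of the clean paths. Lemma 5.5(2) then connects $q$ pairs, and we are done.

In the third outcome we cut the returned set, and $\Sigma$ becomes orientable.

Next, fix a breadth-first tree $T_c$ of $\Gamma$ for every vertex $c$. Suppose some fundamental cycle of some $T_c$ is non-separating and has rank at most $R$. Cut a set witnessing this, and recompute the trees. The new scaffold avoids a non-separating curve, so its genus is smaller. After at most $q$ such steps we have:

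**(C)** *$\Sigma$ is orientable, and every fundamental cycle of rank at most $R$ separates it.*

### 7.2 Scattered terminals

**Lemma 7.3 (Computing a station).** *For each vertex $c$ of $\hat G$ outside the region of the hub, we can compute a station of order $\rho$, with $c$ inside its first ring, such that:*

1. *Its region avoids the core of the hub, and lies outside all but at most $R$ frames of the hub.*
2. *There are $\rho$ disjoint paths in $\hat G$ between its first ring and that of the hub.*
3. *If the regions for $c$ and $c'$ meet, then every shortest radial path between $c$ and $c'$ has rank at most $R$.*

*Proof.* Let $B(j)$ be the set of vertices of level at most $j$ from $c$. Let $r$ be maximal such that $B(r)$ has rank less than $\rho$. Put $\Lambda=12q^2\rho$ and $r'=r+\Lambda+1$.

A shortest radial path to a vertex of $B(r')$ has rank at most $\rho+\Lambda<m$. It cannot meet all frames, so $B(r')$ avoids the core of the hub. Apply Lemma 5.1 with $d=2\rho$, $a=r+2$, and $Q$ containing that core.

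Let $\Gamma'$ be induced by the nodes within distance $2r'+1$ of $c$. The fundamental cycles of $T_c$ in $\Gamma'$ have rank at most $\rho+2\Lambda+2\le R$, so they separate $\Sigma$. Any cycle within $B(r')$ can be pushed into $\Gamma'$, by moving each edge across an incident face. Modulo two it is then a sum of fundamental cycles, so it also separates. Hence Lemma 5.1 gives just one annulus.

Since $B(r+1)$ has rank at least $\rho$, Menger's theorem joins it to the first ring of the hub by $\rho$ disjoint paths. They cross the annulus, and Lemma 5.2 gives a station satisfying (2).

Let $C$ be the outer boundary of the annulus, and let $F_c$ be its closed side containing $c$. We claim that every shortest radial path from $c$ to a vertex $v\in F_c$ has rank at most $R$. We may assume $v\notin B(r')$.

The cycle $C$ separates $v$ from the core of the hub, and pushing it into $\Gamma'$ sweeps over no vertex. So some fundamental cycle $\gamma$ in $\Gamma'$ crosses a fixed curve from $v$ to the core an odd number of times. As $\gamma$ separates $\Sigma$, it separates $v$ from the core. The part of our path beyond $\Gamma'$ lies on the side of $v$. Now delete a set witnessing the rank of $B(r)$, and the vertices of $\gamma$ and of the path that have levels in $(r,r']$. The principal component avoids $\gamma$ and lies on the side of the core, so it avoids the path. We deleted at most $\rho+3\Lambda+3\le R$ vertices. This proves the claim, and (1) follows.

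For (3), suppose $F_c$ meets $F_{c'}$. If their boundaries are disjoint, one contains the other, because both avoid the core. Then the claim applies. Otherwise the two balls $B(r')$ meet. A shortest radial path between $c$ and $c'$ then has at most $2\Lambda+2$ vertices outside the two balls $B(r)$. Its rank is at most $2\rho+2\Lambda+2\le R$. ∎

Say that $v$ is *near* $c$ if the path from $c$ to $v$ in $T_c$ has rank at most $R$.

**Lemma 7.4 (Routing scattered pairs).** *Let $(s_i,t_i)$, $1\le i\le\kappa$, be admissible pairs. Suppose that the $t_i$ are distinct and form a free set, and that $\pi(s_j)$ is not near $\pi(s_i)$ for $i<j$. Then we can find a packing of size $q$.*

*Proof.* The stations of the points $\pi(s_i)$ have disjoint regions. If $t_i$ lies in its own region, then both $s_i$ and $t_i$ are joined within it to the outer ring. So we may assume that this happens fewer than $q$ times. Each $t_i$ lies in at most one region. Hence we can keep $(\kappa-q)/3$ pairs so that no kept $t_i$ lies in a kept region.

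Obtain $G^{\circ\circ}$ from $G^\circ$ by deleting the cores of the kept stations, except for their ports. If $|Y|<\rho$, a path of $G^\circ-Y$ passing through a station can be diverted along a frame that avoids $Y$. So by Menger's theorem the kept $t_i$ can still be linked to $X$ in $G^{\circ\circ}$.

Moreover, no set $Y\subseteq V(G^{\circ\circ})$ of size less than $\rho-5q^3$ separates the ports of a station from $X$. Such a set avoids a spoke and a frame of the station, and a clean path from Lemmas 7.3(2) and 7.2. By Lemma 7.3(1) and (B), that frame is joined to $X$ in $G^\circ-Y$. We divert this connection as before.

Put $b=\kappa(2q+1)^2$, so that $\kappa(b+1)\le\rho-5q^3$. By matroid augmentation, we can link the kept $t_i$ and $b$ ports of every kept station to $X$ simultaneously.

Scan $X$ from left to right. Close an interval as soon as it has received $(2q+1)^2$ paths from a station that has no interval yet, and assign it to that station. Every station gets an interval. By the Erdős–Szekeres theorem, $2q+1$ of its paths arrive there in the order in which they leave the station, or in the reverse order. Call their ends $(i,-q)<\dots<(i,q)$.

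Inside the core of station $i$, join $s_i$ to the first ring, and continue along this ring and the middle spoke. For $1\le a\le q$, join spokes $-a$ and $a$ along the arc of ring $a+1$ that avoids the middle spoke. We now have disjoint paths from $s_i$ to $(i,0)$, from $(i,-a)$ to $(i,a)$, and from $t_i$ to some port $v_i$.

If $q$ of the chords $\{(i,0),v_i\}$ are non-crossing, Lemma 5.5(1) finishes the proof. Otherwise $2q+2$ of them cross. By symmetry, $q+1$ of these have $v_i$ on the right. Drop the one with the rightmost interval, and number the others from left to right. Then $v_1<\dots<v_q$ lie to the right of all $q$ intervals. The chords
$$\{(i+1,-a),(i,a+1)\}\quad(0\le a<q-i),\qquad\{(1,1-j),v_j\}\quad(1\le j\le q)$$
are non-crossing, so we can join them in the core of the hub. The path from $s_j$ then visits $(j,0),(j-1,1),(j-1,-1),\dots,(1,1-j),v_j$, and ends at $t_j$. ∎

### 7.3 Clustered terminals

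Greedily build a list of pairs satisfying the conditions of Lemma 7.4. We may assume that it stops with fewer than $\kappa$ pairs. Call its points $\pi(s_i)$ *centers*. For a pair $(s,t)$ joined by $\mathcal P$, either $\pi(s)$ is near a center, or $t$ is spanned by the $t_i$ in the matroid of free sets. By Lemma 7.1, the latter happens fewer than $\kappa$ times. Repeat with the roles of the two ends exchanged. We get at most $2\kappa$ centers, and at least $q^{158}$ paths of $\mathcal P$ have both base points near centers.

For a center $c$, the root paths of $T_c$ of rank at most $R$ form a subtree. Process these subtrees in turn, giving each new node its parent in the current subtree. This defines a forest $\Phi\subseteq\Gamma$ with at most $2\kappa$ trees, whose root paths have rank at most $2\kappa R$. Hang each tree from a new pendant root.

Order the nodes of $\Phi$ tree by tree, in the preorder that follows the orientation of $\Sigma$. An admissible pair with both base points in $\Phi$ defines an interval in this order. The *leash* of an end is the root path of its base point. Leashes have rank less than $m$, so they avoid the core.

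**Lemma 7.5 (The order is respected).** *Take $j$ such pairs. Suppose that either (a) each is joined by a tied path, or (b) all their ends are joined to ports in $G^\circ$, the paths being disjoint in both cases. Then there are $j/q^{25}$ of the pairs, no two sharing a base point, with the following property.*

- *In case (a), no $q^5$ of their intervals form a crossing family.*
- *In case (b), if their intervals are non-crossing, then no $q^5$ of their chords form a crossing family.*

*Proof.* The paths in (b) meet all frames, so they too are tied. Let $S_i$ be the shadow of the paths of pair $i$. Two pairs $i,i'$ *conflict* if $S_i$ meets $S_{i'}$ or a leash of $i'$, or vice versa.

If $Y$ witnesses the rank of a leash, then the shadow of a tied path can meet the leash only if it meets $Y$. So a leash meets at most $2q\kappa R=2q^{23}$ shadows. With Lemma 3.6, there are at most $5q^{23}j$ conflicts. By Turán's bound, we can keep $j/q^{25}$ pairs without conflicts.

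For each end $z$ of a kept pair $i$, let $z'$ be the vertex of $S_i$ on its leash that is closest to the root. The subtrees below these vertices are disjoint for different pairs. Hence the vertices $z'$ of different pairs are in the same order as their base points. Within a pair, the two vertices $z'$ are equal or incomparable.

Truncate the leashes at the vertices $z'$. The truncated forest meets the shadows only in its leaves. Contract its inner edges, and merge its roots into one point $o$ by adding handles that respect the orientation. The surface is orientable, of Euler genus at most $q+4\kappa<q^5-1$. The edges at $o$ appear in preorder.

In case (a), consider a crossing family of at least two intervals. Each of its pairs has two distinct leaves, joined within $S_i$. We get a crossing family of loops at $o$, and (T) applies.

In case (b), add to $S_i$ the parts of its two leashes below the leaves. If the result is not connected, join its two leaves through a small disk around $o$. These connections can be made disjoint, because the intervals do not cross. We get disjoint curves outside the core that join the chords. Contract the core and apply (T). ∎

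*Proof of Lemma 3.5 for path instances.* Put $\ell=q^{32}$. By Lemmas 7.5(a) and 2.5, there are $\ell^2$ pairs joined by $\mathcal P$ that form a chain $e_1\prec e_2\prec\cdots$. Here $\prec$ is either the series order or the nesting order on intervals. We try both.

Process the admissible pairs with base points in $\Phi$ along a linear extension of $\prec$. For each pair $e$, store a largest free set $D(e)$ among $\emptyset$, $\{e\}$, and the sets $D(f)$ and $D(f)\cup\{e\}$ for $f\prec e$. Every $D(e)$ is a chain.

If $|D(e_i)|=j<\ell$, then Lemma 7.1 gives $|D(e_{i+2j+1})|\ge j+1$. Since $\sum_{j<\ell}(2j+1)=\ell^2$, we find a free chain of $\ell$ pairs.

Link its ends to the ports. By Lemma 7.5(b), some $q^7$ of the chords contain no crossing family of size $q^5$. By Lemma 2.5, some $q$ chords are in series or nested, and we find them by computing longest chains. Lemma 5.5(1) joins them. ∎

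## 8 Approximating edge-disjoint paths

The multicommodity flow relaxation of EDP sends at most one unit for each pair, and at most one unit along each edge. No pair needs to be listed more than $n$ times, so we may assume that there are at most $n^3$ pairs. We use three known results.

1. In randomized polynomial time one can route a $1/\log^{O(1)}n$ fraction of the value of the relaxation integrally, using each edge at most twice [CL16].
2. A $\lambda$-edge-connected graph has $O(n^{2a})$ cuts with at most $a\lambda$ edges [Kar99].
3. If every cut of $H$ has at least a $1/\beta$ fraction of the edges of the same cut in $G$, then the edges of $G$, as unit demands, can be routed fractionally in $H$ with congestion $O(\beta\log n)$ [LLR95, AR98].

**Lemma 8.1 (A skeleton with detours).** *In randomized polynomial time we can compute a subgraph $H\subseteq G$, a set $E_0\subseteq E(H)$ of size $O(n\log^2n)$, and edge-disjoint cycles of $G$, such that:*

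1. *Each cycle has exactly one edge in $H$, and every edge of $E(H)\setminus E_0$ is on one of the cycles.*
2. *With high probability, $H$ keeps an $\Omega(1/\log n)$ fraction of every cut of $G$.*

*Proof.* Let $h=2\lceil\log_2n\rceil+1$ and $\lambda=\lceil100h\ln n\rceil$. While some component has a cut with fewer than $\lambda$ edges, move these edges to $E_0$. This moves at most $\lambda n$ edges, and leaves $\lambda$-edge-connected components and single vertices.

A graph with more than $2n$ edges has a subgraph of minimum degree three, and hence a cycle of length at most $h$. Remove such cycles from the components until at most $2n$ edges remain, and add those edges to $E_0$. Let $H$ consist of $E_0$ and one uniformly random edge of each cycle. This gives (1).

Consider a cut with $j\ge\lambda$ edges in one of the $\lambda$-edge-connected components. Its number of edges in $H$ is a sum of independent indicators with mean at least $j/h$. By Chernoff's bound, it is below $j/(2h)$ with probability at most $e^{-j/(8h)}$. There are $O(n^{2j/\lambda})=O(e^{j/(50h)})$ such cuts. So some cut of size $j$ fails with probability $O(e^{-j/(10h)})=O(n^{-10})$. A union bound over $j$ and the components proves (2), since all edges between components are kept. ∎

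*Proof of Theorem 1.2.* Compute $H$. By Lemma 8.1(2) and the third result above, an optimal routing in $G$ can be simulated fractionally in $H$ with congestion $O(\log^2n)$. So [CL16] routes $x\ge\mathsf{OPT}/\log^{O(1)}n$ pairs in $H$ with congestion two.

Say that two of these paths conflict if they share an edge of $E_0$. There are at most $|E_0|$ conflicts, so we can keep $x^2/(x+2|E_0|)$ paths without conflicts. If an edge is still used twice, send one of its two paths around the rest of its cycle. These detours are edge-disjoint from each other and from $H$. The result is an edge-disjoint routing with ratio
$$\frac{\mathsf{OPT}}{x}\left(1+\frac{2|E_0|}{x}\right)\le\left(1+\frac n{\mathsf{OPT}}\right)\log^{O(1)}n.\qquad∎$$

*Proof of Theorem 1.3.* Attach a new pendant edge at each end of each pair, and pass to the line graph. Packings in this path instance correspond to edge-disjoint routings. So Theorem 3.2 routes $\Omega(\mathsf{OPT}^\delta)$ pairs. The better of this solution and that of Theorem 1.2 has ratio at most
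$$\min\{\mathsf{OPT}^{1-\delta},\,1+n/\mathsf{OPT}\}\log^{O(1)}n=O\big(n^{1/2-\delta/5}\big).\qquad∎$$
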